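# Finitely generated division rings and the failure of the noncommutative Nullstellensatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable division ring embeds in a division ring $D$ whose multiplicative group is generated by two elements. Moreover, $D$ is generated by two elements as a ring, and every countable field occurs as the centre of such a $D$. This solves Latyshev's problem and its multiplicative strengthening. Over every countable field we also construct a finitely generated algebra that is a local principal ideal domain with nonzero Jacobson radical. Consequently, the Nullstellensatz holds for all finitely generated noetherian algebras over a field if and only if the field is uncountable.

## 1. Introduction

Rings are associative and unital, and "countable" includes finite. An algebra over a field is *affine* if it is finitely generated as an algebra. A ring is *Jacobson* if all its prime factor rings have zero Jacobson radical.

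Building on Amitsur and Small [2], Aryapoor [4] proved a strong one-sided Nullstellensatz for polynomial rings in central variables over a division ring. He also proved it over fully bounded noetherian Jacobson coefficient rings, and for algebras whose dimension is less than the cardinality of the base field.

In commutative algebra, finite generation alone is enough for the Nullstellensatz. The basic problem is whether it is also enough for division rings and noncommutative noetherian rings.

1. Is every affine division algebra over a field $k$ algebraic over $k$?
2. (Latyshev's problem.) Is every division ring that is finitely generated as a ring finite?
3. Is every division ring with finitely generated multiplicative group finite?
4. Is every affine noetherian algebra Jacobson?

### Previous results

Amitsur's theorems [1] answer Questions 1 and 4 positively over uncountable fields. Goodearl and Letzter [13] recently proved that many natural transcendental division algebras are not affine, even over countable fields. They ask whether a skew rational function field over a division algebra can ever be affine.

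Question 2 is recorded as open in [6, Remark 5.12], and Question 3 in [3]. Atkarskaya, Kanel-Belov, Plotkin and Rips [5] developed small cancellation methods for rings as a first step towards a counterexample to Question 3. Cohn proved that every countable division ring embeds in one generated by two elements *as a division ring*, that is, with inversion allowed [10, Chapter 5].

A recent OpenAI preprint [16] answers Kurosh's problem by constructing a division ring of characteristic zero that is algebraic, affine and infinite-dimensional over its centre. That statement concerns generation over an infinite centre and does not decide Questions 1–4. Our results do not use it.

Affine algebras with non-nil Jacobson radical go back to Beidar [7], and Gubarev [14] has given finitely presented examples. I know of no earlier noetherian example. The known positive cases of Question 4 are surveyed in [8, §2].

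### New results

All four questions have negative answers.

**Theorem A.** *Let $K$ be a countable division ring and $k$ a subfield of its centre. Then $K$ embeds in a division ring $D$, with centre exactly $k$, such that:*

1. *the group $D^\times$ is generated by two elements;*
2. *the ring $D$ is generated by two elements;*
3. *$D=E(t;\sigma)$ is a skew rational function field, so $D$ is infinite and is not algebraic over $k$.*

The number two is optimal in both statements, since $D$ is noncommutative.

**Theorem B.** *For every countable field $k$ there is an affine $k$-algebra $V$ which is a domain and has a nonzero central nonunit $\pi$ such that every nonzero left or right ideal equals $\pi^mV$ for some $m\ge0$. In particular, $V$ is a local principal ideal domain with Jacobson radical $\pi V\neq0$.*

### Methods

For Theorem A we construct a division ring $E$ with an automorphism $\sigma$ such that a single $\sigma$-orbit generates $E^\times$ and homogeneous linear difference equations have nonzero solutions. The second property makes every skew polynomial a product of constants, $t$ and $t-1$.

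This use of difference equations goes back to Cozzens [12]. Goodearl and Letzter [13, §2] observe that, in his example, the quotient division ring is finitely generated over the noncentral coefficient field. The main new step is to make one orbit generate $E^\times$. We use a back-and-forth construction that keeps infinitely many free group words in reserve. The first reserve consists of conjugates $z^nyz^{-n}$, as in the embedding theorems of Higman–Neumann–Neumann [15] and Cohn.

Theorem B is proved by a different method, based on the implicit function theorem over $k((s))$. Its proof uses only Section 2.

## 2. Free families

Fix a countable field $k$. A *division algebra* is a division ring containing $k$ in its centre, and homomorphisms are $k$-linear. We write $A(S)$ for the division subalgebra generated by $A$ and $S$, and $[a,b]=ab-ba$.

An $n\times n$ matrix over a ring is *full* if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. We use three standard theorems of Cohn on free ideal rings (firs).

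* **(C1)** If $R$ is a fir, the ring $U(R)$ obtained by universally inverting all full matrices is a division ring. It contains $R$ and is generated by $R$ as a division ring [11, §7.5].
* **(C2)** The ring coproduct of a family of division rings over a common division subring is a fir containing each factor [10, §5.3].
* **(C3)** The tensor ring $T_A(M)$ of a bimodule $M$ over a division ring $A$ is a fir [11, §§2.4, 2.6].

If $R$ is countable, so is $U(R)$. If $k$ is central in $R$, it is central in $U(R)$. A non-full matrix cannot become invertible over a division ring, so we have the following test.

> **(T)** If a square matrix over a fir $R$ becomes invertible under some homomorphism to a division ring, then it is invertible over $U(R)$.

For division algebras $C_1,C_2$ containing a division algebra $B$, put
$$C_1\circ_BC_2=U(C_1*_BC_2).$$

For a division algebra $A$ and a family $X=(X_i)$ of variables, put $A\langle X\rangle=A*_kk\langle X\rangle$. The variables commute with $k$, but not with the rest of $A$. This ring is the tensor ring of $\bigoplus_i A\otimes_kA$, so we may define
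$$A\{X\}=U(A\langle X\rangle).$$

A family $u=(u_i)$ in a division algebra $C\supseteq A$ is **free over $A$** if there is an embedding $A\{X\}\to C$ fixing $A$ and sending $X_i$ to $u_i$. The image is then $A(u)$. By (C1), freeness means that $M(u)$ is invertible over $C$ for every full matrix $M(X)$ over $A\langle X\rangle$. Freeness is unaffected by enlarging $C$.

**Lemma 1.**

(a) *Let $u,u'$ be families with the same index set, free over $A,A'$ respectively. Every isomorphism $A\to A'$ extends to an isomorphism $A(u)\to A'(u')$ sending $u$ to $u'$. If $u$ is a column of length $r$ and $P\in GL_r(A)$, then $Pu$ is free over $A$ and $A(Pu)=A(u)$.*

(b) *If $u$ is free over $A$, then every subfamily of $u$ is free over every division subalgebra $B\subseteq A$.*

(c) *A concatenated family $(u,v)$ is free over $A$ if and only if $u$ is free over $A$ and $v$ is free over $A(u)$.*

(d) *In $C_1\circ_BC_2$, every family in $C_1$ that is free over $B$ is free over $C_2$. The same holds with $C_1,C_2$ exchanged.*

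*Proof.* (a) Ring isomorphisms preserve full matrices, and the substitution $X\mapsto PX$ is an automorphism of $A\langle X\rangle$.

(b) Let $Y$ be a subfamily of $X$. Map $A\langle X\rangle$ to $A\circ_B B\{Y\}$ by fixing $A$ and $Y$ and sending the other variables to zero. Every full matrix over $B\langle Y\rangle$ becomes invertible. By (T), it is invertible over $A\{X\}$.

(c) Let $X,Y$ be disjoint families. By (b), $A\{X\}$ embeds in $A\{X,Y\}$. This gives a homomorphism
$$A\{X\}\langle Y\rangle\longrightarrow A\{X,Y\}.$$
Under it, every full matrix over $A\langle X,Y\rangle$ becomes invertible. By (T), such a matrix is invertible over $A\{X\}\{Y\}$. Hence there is an embedding $A\{X,Y\}\to A\{X\}\{Y\}$ fixing $A,X,Y$. These elements generate the target, so the embedding is an isomorphism. Both implications follow.

(d) Let $u$ be a family in $C_1$ that is free over $B$. By (a) and (b), we can identify $B(u)\subseteq C_1$ with $B(X)\subseteq C_2\{X\}$, matching $u$ with $X$. Form
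$$\Delta=C_1\circ_{B(u)}C_2\{X\}.$$
The embeddings of $C_1$ and $C_2$ in $\Delta$ agree on $B$, so they induce a homomorphism $C_1*_BC_2\to\Delta$. Let $M(X)$ be full over $C_2\langle X\rangle$. The matrix $M(u)$ over $C_1*_BC_2$ maps to $M(X)$, which is invertible over $\Delta$. By (T), $M(u)$ is invertible over $C_1\circ_BC_2$. ∎

For an automorphism $\sigma$ of a division algebra $E$, let $E[t;\sigma]$ be the skew polynomial ring with $te=\sigma(e)t$. Its Ore division ring of fractions is $E(t;\sigma)$.

**Lemma 2.** *Let $L$ be a division algebra and $C_0=U(L*_kk(y)*_kk(z))$, where $k(y)$ and $k(z)$ are rational function fields. Then $y$ and $z$ are each free over $L$. The sequence $(z^nyz^{-n})_{n\ge1}$ is free over $L(y)$, and $(y^nzy^{-n})_{n\ge1}$ is free over $L(z)$.*

*Proof.* Let $N=L\{X_n:n\in\mathbb Z\}$, with the automorphism $\tau$ that fixes $L$ and sends $X_n$ to $X_{n+1}$. Both $X_0$ and $t$ are transcendental over $k$ in $N(t;\tau)$. So there is a homomorphism
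$$L*_kk(y)*_kk(z)\to N(t;\tau),\qquad y\mapsto X_0,\quad z\mapsto t,$$
fixing $L$. It sends $z^nyz^{-n}$ to $X_n$. By (T), the family $(z^nyz^{-n})_{n\in\mathbb Z}$ is free over $L$ in $C_0$. Lemma 1(b),(c) gives the assertions about $y$. Those about $z$ follow by symmetry. ∎

The next lemma is needed only for Theorem A(2) and Theorem B.

**Lemma 3.** *Let $E$ be a countable division algebra, let $(b_n)_{n\ge0}$ in $E$ be free over $k$, and let $(c_n)_{n\ge0}$ be any sequence in $E$. Some countable division algebra containing $E$ has an element $h$ with $[h,b_n]=c_n$ for all $n$.*

*Proof.* Put $F=k(b_0,b_1,\dots)\cong k\{X\}$, and let $\eta$ be a central variable. The homomorphism
$$k\langle X\rangle\to E[\eta]/(\eta^2),\qquad X_n\mapsto b_n+c_n\eta,$$
inverts all full matrices, because it does so modulo $\eta$. It therefore extends to $F$. The extension has the form $f\mapsto f+\delta(f)\eta$, where $\delta:F\to E$ is a $k$-derivation with $\delta(b_n)=c_n$.

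Choose a left $F$-basis $(e_i)$ of $E$. Define $H\in M=\operatorname{End}_k(E)$ by
$$H\Big(\sum f_ie_i\Big)=\sum\delta(f_i)e_i.$$
Make $M$ an $E$-bimodule by composing, on either side, with left multiplication operators. Let $I\in M$ be the identity operator. The Leibniz rule gives $Hb_n-b_nH=c_nI$. Also $eI=Ie$ for all $e\in E$.

These identities hold in degree one of $T_E(M)$, hence in the division algebra $U(T_E(M))$. There $I$ is nonzero and commutes with $E$. Thus $h=HI^{-1}$ satisfies $[h,b_n]=c_n$, and $E(h)$ is the required extension. ∎

## 3. An automorphism with a generating orbit

**Proposition 4.** *Let $L$ be a countable division algebra, let $C_0,y,z$ be as in Lemma 2, and let $C_1\supseteq C_0$ be a countable division algebra. There are a countable division algebra $E\supseteq C_1$ and an automorphism $\sigma$ of $E$, fixing $L$ pointwise, with the following properties.*

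(i) *The elements $\sigma^i(y)$, $i\in\mathbb Z$, generate the group $E^\times$.*

(ii) *For every $r\ge1$ and $c_0,\dots,c_{r-1}\in E$ with $c_0\ne0$, the equation*
$$\sigma^r(x)+c_{r-1}\sigma^{r-1}(x)+\dots+c_0x=0$$
*has a solution $x\in E$ such that $(x,\sigma x,\dots,\sigma^{r-1}x)$ is free over $k(c_0,\dots,c_{r-1})$. In particular, $x\ne0$.*

*Proof.* Let $C\supseteq C_1$ be a countable division algebra, and let $p:A\to A'$ be an isomorphism between division subalgebras of $C$. Let $G(p)$ be the smallest subgroup of $C^\times$ that contains $y$ and is closed under $p$ and $p^{-1}$ wherever they are defined. Extending $C$ and $p$ can only enlarge $G(p)$.

Call $(C,p)$ **admissible** if $G(p)$ contains

* an infinite sequence $u=(u_1,u_2,\dots)$ that is free over $A$, and
* an infinite sequence $u'=(u'_1,u'_2,\dots)$ that is free over $A'$.

No independence between $u$ and $u'$ is required.

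By Lemmas 1(a) and 2, there is an isomorphism $p_1:L(y)\to L(z)$ fixing $L$ and sending $y$ to $z$. Since $y,z\in G(p_1)$, Lemma 2 shows that $(C_1,p_1)$ is admissible.

We give three ways of extending an admissible pair $(C,p)$ to an admissible pair $(C^+,p^+)$.

**Move 1: put $C$ in the domain, or in the range.** Extend $p$ to an isomorphism $p^+:C\to\widetilde C$, where $\widetilde C$ is a new copy of $C$ containing $A'$ as its copy of $A$. Put
$$C^+=C\circ_{A'}\widetilde C.$$
The sequence $p^+(u)$ lies in $\widetilde C$ and is free over $A'$. By Lemma 1(d), it is free over the new domain $C$. The sequence $u'$ lies in $C$ and is free over $A'$, so it is free over the new range $\widetilde C$. Both sequences lie in $G(p^+)$. Hence $(C^+,p^+)$ is admissible.

Admissibility is symmetric in $p$ and $p^{-1}$. Applying the same construction to $p^{-1}$ puts $C$ in the range instead.

**Move 2: put a given nonzero $e\in A'$ in $G(p^+)$.** Keep $C^+=C$. The element $u_1$ is free over $A$, and $eu'_1$ is free over $A'$. By Lemma 1(a), $p$ extends to
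$$p^+:A(u_1)\to A'(u'_1),\qquad p^+(u_1)=eu'_1.$$
Then
$$e=p^+(u_1)\,(u'_1)^{-1}\in G(p^+).$$
By Lemma 1(c), the sequences $(u_2,u_3,\dots)$ and $(u'_2,u'_3,\dots)$ are free over the new domain and range respectively. So $(C,p^+)$ is admissible.

**Move 3: solve an equation with coefficients $c_0,\dots,c_{r-1}\in A'$, where $c_0\ne0$.** Put $C^+=C\{x\}$, with $x=(x_0,\dots,x_{r-1})$ a family of new variables. By Lemma 1(b), $x$ is free over every division subalgebra of $C$. The family
$$x'=\Big(x_1,\dots,x_{r-1},\,-\sum_{i=0}^{r-1}c_ix_i\Big)$$
is obtained from $x$ by a companion matrix over $A'$. This matrix is invertible because $c_0\neq0$. By Lemma 1(a), $p$ extends to $p^+:A(x)\to A'(x)$ with $p^+(x)=x'$.

Since $u$ is free over $A$ and $x$ is free over $A(u)$, two applications of Lemma 1(c) show that $u$ is free over $A(x)$. Likewise $u'$ is free over $A'(x)$. So $(C^+,p^+)$ is admissible. For any automorphism $\sigma$ extending $p^+$, the element $x_0$ is a solution of the kind required in (ii).

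**Passing to the limit.** We build an increasing sequence of admissible pairs $(C_n,p_n)$, starting with $(C_1,p_1)$. When $C_n$ has been constructed, fix a list of its countably many *tasks*. There is one task for each element of $C_n^\times$ and one for each coefficient tuple over $C_n$ as in (ii).

To construct $(C_{n+1},p_{n+1})$, first use Move 1 twice, so that both the domain and the range contain $C_n$. Then use Moves 2 and 3 to perform the first $n$ tasks on each of the first $n$ lists. This takes finitely many moves, so the resulting pair is admissible.

Put $E=\bigcup C_n$ and $\sigma=\bigcup p_n$. Then $\sigma$ is an automorphism of $E$ fixing $L$. Every task is eventually performed. This proves (ii) and shows that $E^\times=G(\sigma)$. Finally, $G(\sigma)$ is exactly the subgroup generated by the $\sigma^i(y)$, which proves (i). ∎

## 4. Proof of Theorem A

**Construction.** Start with $K\{b_0,b_1,\dots\}$. The $b_n$ are free over $k$ by Lemma 1(b). Three applications of Lemma 3 give a countable extension $L$ with elements $h_3,h_4,h_5$ such that
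$$[h_i,b_n]=\delta_{in}\qquad(i=3,4,5;\ n\ge0),$$
where $\delta_{in}$ is the Kronecker symbol.

Form $C_0\supseteq L$ as in Lemma 2. Two more applications of Lemma 3 give a countable $C_1\supseteq C_0$ with elements $g,h_0$ such that
$$[g,b_n]=b_{n+1}\quad(n\ge0),\qquad \big([h_0,b_n]\big)_{n\ge0}=(g,\,y,\,y^{-1},\,0,\,0,\dots).$$
Take $(E,\sigma)$ from Proposition 4, and put
$$D=E(t;\sigma).$$
Then $K\subseteq D$, and assertion (3) holds.

**The multiplicative group.** We claim that every nonzero $f=\sum_{i=0}^rc_it^i\in E[t;\sigma]$ is a product of elements of $E^\times\cup\{t,t-1\}$. We use induction on $r=\deg f$, the case $r=0$ being clear.

If $c_0=0$, factor out $t$ on the right. Otherwise, divide the coefficients on the left by $c_r$ and apply Proposition 4(ii). This gives $x\in E^\times$ with $\sum_i c_i\sigma^i(x)=0$. Therefore
$$fx=\sum_ic_i\sigma^i(x)t^i=\sum_ic_i\sigma^i(x)(t^i-1)=q\cdot(t-1)$$
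for a polynomial $q$ of degree $r-1$. Thus $f=q\cdot(t-1)x^{-1}$, and the claim follows.

Consequently $E^\times$, $t$ and $t-1$ generate $D^\times$. Since $t^iyt^{-i}=\sigma^i(y)$, Proposition 4(i) gives
$$E^\times\subseteq\langle y,t\rangle,\qquad D^\times=\langle y,\ t,\ t-1\rangle.\tag{1}$$

By Proposition 4(ii), choose $a\in E^\times$ with $\sigma(a)=ya$. Put $w=a(t-1)$. Then
$$twt^{-1}w^{-1}=\sigma(a)a^{-1}=y.$$
So $\langle t,w\rangle$ contains $y$, hence $E^\times$, hence $a^{-1}w=t-1$. We conclude that $D^\times=\langle t,w\rangle$.

**Ring generators.** Put
$$h=h_0+h_3t+h_4t^{-1}+h_5(t-1)^{-1}.$$
The element $t$ commutes with each $b_n$, because $\sigma$ fixes $L$. Hence the commutators $[h,b_n]$ for $n=0,\dots,5$ are
$$g,\quad y,\quad y^{-1},\quad t,\quad t^{-1},\quad(t-1)^{-1}.$$
The subring generated by $h$ and $b_0$ contains $g=[h,b_0]$. It therefore contains every $b_n$, and so all six displayed elements. By (1), it contains $D^\times$ and equals $D$.

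**The centre.** Clearly $k$ is central. Expand a central element of $D$ as a skew Laurent series $\sum f_it^i\in E((t;\sigma))$. Commuting with $E$ gives
$$f_i\sigma^i(x)=xf_i\qquad(x\in E,\ i\in\mathbb Z).$$

Suppose $f_i\ne0$, and put $A=k(f_i)$. Apply Proposition 4(ii) with $r=|i|+1$, $c_0=f_i$ and the other coefficients zero. We obtain a family $(x_0,\dots,x_{|i|})$, free over $A$, with $x_j=\sigma^j(x_0)$. Choose $j$ such that both $j$ and $j+i$ lie in $\{0,\dots,|i|\}$. Then $f_iX_{j+i}=X_jf_i$ in $A\langle X\rangle$.

The degree-one part of this ring is a direct sum of copies of $A\otimes_kA$, one for each variable. Hence $i=0$ and $f_0\otimes1=1\otimes f_0$, which forces $f_0\in k$. The centre of $D$ is therefore $k$. ∎

## 5. Proof of Theorem B

We construct $V$ as a direct limit of quotients of one affine algebra. Each quotient is a ring of analytic functions in infinitely many parameters. At each step we use up finitely many parameters to bring one more element into the required form.

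### Analytic maps

Let $\kappa=k((s))$, with the $s$-adic absolute value. A map between open subsets of ultrametric Banach spaces over $\kappa$ is *analytic* if near each point $a$ it has an expansion
$$\sum_{n\ge0}F_n(x-a,\dots,x-a),$$
where the $F_n$ are bounded $n$-linear maps whose norms grow at most exponentially.

We use the following standard facts, valid in every characteristic [9, §§4–5].

* Such a series defines an analytic map on a sufficiently small ball.
* Composites of analytic maps are analytic. So are multiplication and inversion in a Banach algebra.
* **Implicit function theorem.** Suppose $\Phi(x,v)$ is analytic near $(0,0)$, that $\Phi(0,0)=0$, and that $\partial_v\Phi(0,0)$ is the identity. Then there is an analytic map $v(x)$, defined near $0$, with $v(0)=0$ and $\Phi(x,v(x))=0$.

### Charts

There is a countable division algebra $E$ with elements $g,b_0,b_1,\dots$ and $k$-linear maps $\rho_n:E\to E$ such that
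$$[g,b_n]=b_{n+1},\qquad[\rho_n(e),b_m]=\delta_{nm}e\qquad(e\in E;\ m,n\ge0).\tag{2}$$
To see this, start with $k\{b_0,b_1,\dots\}$ and adjoin $g$ by Lemma 3. For each of the countably many pairs $(n,e)$, adjoin in turn an element $h$ with $[h,b_m]=\delta_{nm}e$ for all $m$. Take the union, repeat this process countably many times, and let $E$ be the final union. Define $\rho_n$ by choosing solutions on a $k$-basis of $E$.

Let $\Omega=E((s))$, with $s$ central. This is a division ring and a Banach $\kappa$-algebra. Applied coefficientwise, the $\rho_n$ become $\kappa$-linear maps $\Omega\to\Omega$ of norm at most one, and (2) holds for all $e\in\Omega$.

Let $P$ be the Banach space of sequences $c=(c_0,c_1,\dots)$ in $\Omega$ tending to zero, with the supremum norm. Finitely supported sequences are dense in $P$. Write points of $\kappa\times P$ as $(\varepsilon;c)$. For an open neighbourhood $W$ of the origin, let $\mathcal O(W)$ be the algebra of analytic maps $W\to\Omega$.

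Consider the countable affine $k$-algebra
$$R=k[\pi,s,s^{-1}]\otimes_k k\langle B,G,Z\rangle.$$
A **chart** is a $k[s,s^{-1}]$-algebra homomorphism $\varphi:R\to\mathcal O(W)$, for some such $W$, with two properties:

* $\varphi(\pi)$ is the coordinate function $\varepsilon$;
* $\varphi(R)$ contains every coordinate function $c_n$.

A chart exists. On $W=\kappa\times P$, define
$$\varphi_0(\pi)=\varepsilon,\qquad \varphi_0(B)=b_0,\qquad\varphi_0(G)=g,\qquad\varphi_0(Z)=\sum_{n\ge0}\rho_n(c_n).$$
The last expression is a bounded linear function of $c$. By (2), the image contains every constant $b_n$ and every coordinate $c_n=[\varphi_0(Z),b_n]$.

**Lemma 5.** *For every chart $\varphi$ and every $d\in R$, there is a chart $\varphi'$ with $\ker\varphi\subseteq\ker\varphi'$ such that either $\varphi'(d)=0$, or $\varphi'(d)=\varepsilon^mu$ for some $m\ge0$ and some unit $u$ of the ring $\varphi'(R)$.*

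*Proof.* We change $\varphi$ only by shrinking its neighbourhood and by precomposing with analytic maps that preserve the coordinate $\varepsilon$. These operations can only enlarge the kernel.

*Step 1: extract a power of $\varepsilon$.* Shrink $W$ to a small ball $W_1\times W_2$ on which $\varphi(d)$ is given by its power series at the origin. Collecting powers of the scalar variable $\varepsilon$ gives
$$\varphi(d)=\sum_{j\ge0}\varepsilon^jd_j(c).$$
If all $d_j$ vanish identically on $W_2$, we are done. Otherwise let $m$ be least such that $d_m$ does not vanish identically. Then
$$\varphi(d)=\varepsilon^mf,\qquad f=\sum_{j\ge m}\varepsilon^{j-m}d_j(c).$$
The series for $f$ converges on the same ball, so $f\in\mathcal O(W)$.

By density and continuity, there is a finitely supported $a=(a_0,\dots,a_{l-1},0,0,\dots)\in W_2$ with $f(0;a)=d_m(a)\ne0$. Precompose $\varphi$ and $f$ with
$$(\varepsilon;c_0,c_1,\dots)\longmapsto(\varepsilon;a_0,\dots,a_{l-1},c_0,c_1,\dots).$$
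The result is a chart, since the old coordinate $c_{l+n}$ becomes the new coordinate $c_n$. Now $f$ is nonzero at the origin. After shrinking $W$ again, we have $\varphi(d)=\varepsilon^mf$ with both $f$ and its pointwise inverse $f^{-1}$ in $\mathcal O(W)$.

*Step 2: put $f$ and $f^{-1}$ in the image.* Consider the equations
$$\begin{aligned}
\alpha-\lambda f(\varepsilon;\alpha,\beta,c_0,c_1,\dots)&=0,\\
\beta-\lambda f(\varepsilon;\alpha,\beta,c_0,c_1,\dots)^{-1}&=0,
\end{aligned}\tag{3}$$
with unknowns $(\alpha,\beta)\in\Omega^2$ and parameters $(\lambda,\varepsilon,c)\in\kappa\times\kappa\times P$. They hold when all unknowns and parameters are zero. At that point the derivative with respect to $(\alpha,\beta)$ is the identity. The implicit function theorem therefore gives an analytic solution for all sufficiently small parameters.

Fix $\lambda=s^N$ with $N$ large. We obtain analytic functions $\alpha(\varepsilon;c)$ and $\beta(\varepsilon;c)$, on a neighbourhood $W'$ of the origin, that satisfy (3). They define an analytic map
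$$\theta:W'\to W,\qquad\theta(\varepsilon;c)=\big(\varepsilon;\alpha(\varepsilon;c),\beta(\varepsilon;c),c_0,c_1,\dots\big).$$

Put $\varphi'(r)=\varphi(r)\circ\theta$ for $r\in R$. Since $\varphi(R)$ contains all the old coordinates, $\varphi'(R)$ contains $\alpha$, $\beta$ and all the new coordinates. In particular, $\varphi'$ is a chart. By (3),
$$u=s^{-N}\alpha=f\circ\theta\qquad\text{and}\qquad s^{-N}\beta=(f\circ\theta)^{-1}$$
are mutually inverse elements of $\varphi'(R)$. Finally, $\varphi'(d)=\varepsilon^mu$. ∎

### The limit

Enumerate $R$ as $r_1,r_2,\dots$. Starting with $\varphi_0$, obtain $\varphi_n$ by applying Lemma 5 to $\varphi_{n-1}$ and $r_n$. Put
$$V=R\Big/\bigcup_n\ker\varphi_n.$$
This is an affine $k$-algebra in which $\pi$ is central. It is a quotient of every $\varphi_n(R)$. Hence each element of $V$ is either zero or a power of $\pi$ times a unit.

No $\pi^m$ lies in the kernel of a chart, because $\varepsilon^m$ does not vanish identically on any neighbourhood of the origin. No element $1-\pi r$ lies in such a kernel, because its image takes the value $1$ at the origin. Thus $\pi$ is neither nilpotent nor invertible in $V$.

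For units $u,v$ we have $(\pi^mu)(\pi^nv)=\pi^{m+n}uv\ne0$, so $V$ is a domain. A nonzero left or right ideal contains $\pi^m$ whenever it contains $\pi^mu$ for a unit $u$. It therefore equals $\pi^mV$ for the least such $m$. ∎

## 6. Consequences

Aryapoor [4] calls a ring *G-left Jacobson* if it satisfies his strong one-sided Nullstellensatz. He shows that this is equivalent to the following condition. For every left ideal $I$, each element $a$ lying in all maximal left ideals containing $I$ satisfies $a^n\in\sum_{i<n}Ia^i$ for some $n\ge1$.

**Corollary 6.** *For a field $k$, the following are equivalent.*

1. *$k$ is uncountable.*
2. *Every affine division algebra over $k$ is algebraic over $k$.*
3. *Every affine noetherian $k$-algebra is Jacobson.*
4. *Every affine noetherian $k$-algebra is G-left Jacobson.*

*Proof.* If $k$ is uncountable, an affine algebra has dimension less than $|k|$. Then (2) and (3) follow from Amitsur's theorems [1] (see also [8, §2]), and (4) follows from [4, §3.1].

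If $k$ is countable, Theorem A with $K=k$ refutes (2). The algebra $V$ of Theorem B is a noetherian domain with nonzero Jacobson radical, which refutes (3). It also refutes (4): take $I=0$ and $a=\pi$. ∎

Every one-sided ideal of $V$ is two-sided, so $V$ is fully bounded. Thus the Jacobson hypothesis in Aryapoor's theorem on fully bounded noetherian rings [4, §3.3] cannot be replaced by finite generation.

Theorem A also answers the closing question of [13]: a skew rational function field $E(t;\sigma)$ can be affine over its centre.

Finally, $D\rtimes D^\times$ is generated by the two generators of $D^\times$ and the translation by $1$. It is an infinite, finitely generated, split sharply 2-transitive group. André and Guirardel [3] noted that no finitely generated example of this form was known.
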